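\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}\newcommand{\E}{\mathbb{E}}\renewcommand{\P}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\cB}{\mathcal{B}}\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\lc}{lc}\DeclareMathOperator{\End}{End}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\title{Continuity of asymptotic entropy on linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that asymptotic entropy is continuous on every finitely generated linear group, over any field. Continuity holds at every non-degenerate step distribution with a finite second moment, with respect to pointwise convergence together with convergence of second moments. The group need not be discrete or semisimple, and the measures need not be symmetric. Non-degeneracy cannot be dropped, and the exponent two cannot be lowered. We also show that continuity is inherited by a large class of extensions, and deduce the same result for all finitely generated metabelian groups.
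\end{abstract}
\maketitle

\section{Introduction}
Let $\mu$ be a probability measure on a countable group $G$, and write $H(\mu)$ for its Shannon entropy.

\begin{defn}
The \emph{asymptotic entropy} of $\mu$ is $h(\mu)=\lim_n H(\mu^{*n})/n=\inf_n H(\mu^{*n})/n$.
\end{defn}

This quantity goes back to Avez \cite{Av}. When $H(\mu)<\infty$, it vanishes exactly when the Poisson boundary is trivial \cite{De,KV}. Erschler asked whether it depends continuously on $\mu$ \cite[Section 6]{Er04}, and gave the first positive results and a counterexample with a degenerate limit in \cite{Er11}. Recall that $\mu$ is \emph{non-degenerate} if its support generates $G$ as a semigroup.

Continuity was proved for hyperbolic groups in \cite{EK,GMM}. Silva \cite{Si25} proved it for wreath products over hyper-FC-central groups of at least cubic growth, and later for free solvable groups \cite{Si26}. He also showed that it follows from the weak continuity of harmonic measures on a common model of the Poisson boundary. This covers, for instance, discrete subgroups of $\mathrm{SL}_d(\R)$ under moment conditions \cite[Section 8.2]{Si25}. We refer to \cite{Si25} for further history.

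\subsection{Continuity of entropy on linear groups}
Our main result treats all linear groups, and uses no description of the Poisson boundary. We denote by $|g|$ the word length.

\begin{thm}\label{main}
Let $G$ be a finitely generated subgroup of $\GL_m(\K)$, where $\K$ is any field. Let $\mu$ be a non-degenerate probability measure on $G$, and let $\{\mu_k\}_{k\ge1}$ be probability measures on $G$ such that
\begin{equation}\label{adm}
\mu_k(g)\to\mu(g)\ \text{ for all } g\in G,\qquad \sum_g|g|^2\mu_k(g)\to\sum_g|g|^2\mu(g)<\infty.
\end{equation}
Then $\lim_k h(\mu_k)=h(\mu)$.
\end{thm}

In particular, on any finitely generated linear group, $h$ is continuous on the set of non-degenerate measures supported in a given finite set. Examples include $\mathrm{SL}_d(\Z[x])$, $\Z^d\rtimes\mathrm{SL}_d(\Z)$, polycyclic groups, and Baumslag's finitely presented metabelian groups.

Both hypotheses are needed. Erschler's example with a degenerate limit \cite[Lemma 4]{Er11} lives on the linear group $\Z/2\Z\wr D_\infty$. Second moments cannot be replaced by $p$-th moments for any $p<2$. Indeed, the linear group $\Z/2\Z\wr\Z^2$ carries a symmetric non-degenerate measure with a finite $p$-th moment whose projection to $\Z^2$ is transient. It has positive asymptotic entropy \cite[Theorem 3.1]{Er04}, while its symmetric truncations have $h=0$ \cite{KV}. On $A\wr\Z^d$ with $d\ge3$, the theorem of \cite{Si25} needs no moment condition, and so it is not contained in ours.

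\subsection{Extensions and metabelian groups}
Call a normal subgroup $N$ of $G$ \emph{linearly filtered} if there are normal subgroups $N=N_0\supseteq\dots\supseteq N_s=\{e\}$ of $G$ such that each $N_i/N_{i+1}$, with the conjugation action, embeds equivariantly in the additive group of a finite-dimensional representation of $G$. The field may depend on $i$.

\begin{thm}\label{ext}
Let $N$ be a linearly filtered normal subgroup of a finitely generated group $G$. Let $\mu$ be non-degenerate, assume \eqref{adm}, and denote by bars the projections to $G/N$. Then
\[\liminf_k\big(h(\mu_k)-h(\bar\mu_k)\big)\ge h(\mu)-h(\bar\mu).\]
In particular, $h(\bar\mu_k)\to h(\bar\mu)$ implies $h(\mu_k)\to h(\mu)$.
\end{thm}

\begin{cor}\label{meta}
Theorem \ref{main} holds for all finitely generated virtually metabelian groups.
\end{cor}

\subsection{Sketch of the proof of Theorem \ref{main}}
Upper semicontinuity is standard. For the other inequality we show that little information about the first half of a trajectory is lost in its endpoint, uniformly in $k$.
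\begin{enumerate}
\item The group is an extension of a block diagonal group by finitely many abelian layers. Following \cite{Si25,Si26,FS}, we condition on a coarse trajectory in the quotient. Each layer then becomes a sum of independent random vectors.
\item Consider an irreducible representation of dimension at least two. Two trajectories with the same endpoint stay close at almost every absolute value of the field, so their discrepancy has sublinear height. But a random product quickly increases the height of every non-zero vector. Hence a sublinear number of increments pins down the midpoint. Such pin-down arguments appear in \cite{CFFT}, and all places of $\mathbb Q$ are used together in \cite{BS}.
\item There remain the layers on which $G$ acts by a character. If the character has a drift, we use the product formula. If not, the answer depends on the transcendence degree $t$ of its values, as in the work of Erschler and Frisch \cite{EF}. In low degree their cautiousness argument shows that the layer has no entropy. For $t\ge3$, valuations give a transient walk on $\Z^3$, and collisions are rare.
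\item The hardest case is $t=2$ in characteristic zero, which is the case left open in \cite{EF} and studied in \cite{EFR}. Here valuations only give a recurrent planar walk, so collisions occur at infinitely many scales. We separate the colliding pieces, one scale at a time, using the fact that an exponential is badly approximated by rational functions.
\end{enumerate}

\subsection{Organization}
Section \ref{s2} contains preliminaries, and Section \ref{s3} reduces extensions to random sums. Sections \ref{s4} and \ref{s5} treat representations of dimension at least two. Sections \ref{s6} and \ref{s7} treat characters. The main results are deduced in Section \ref{s8}.

\section{Preliminaries}\label{s2}
\subsection{Convergence of probability measures}
Fix a finite symmetric generating set $S\ni e$ of $G$, and write $w_n=g_1\cdots g_n$ for the random walk. Condition \eqref{adm} means that $\mu_k\to\mu$ in total variation and that $|g|^2$ is uniformly integrable. Since $G$ grows at most exponentially, $H(Z)\le C(1+\E|Z|)$ for any $G$-valued random variable $Z$. Applied to the tails, this gives $H(\mu_k^{*n})\to H(\mu^{*n})$ for each $n$. Therefore
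\begin{equation}\label{usc}\limsup_k h(\mu_k)\le h(\mu).\end{equation}

Non-degeneracy and \eqref{adm} are preserved by homomorphic images, by $\mu\mapsto(\mu+\delta_e)/2$, and by convolution powers of such lazy measures. They are also preserved by passing to the first return measure on a subgroup of finite index. Indeed, the return time $\vartheta$ has exponential tails uniformly for large $k$, and $|w_\vartheta|^2\le2\sum_i i^2|g_i|^2\mathbf 1_{\vartheta\ge i}$, where $g_i$ is independent of $\{\vartheta\ge i\}$. These last three operations multiply $h$ by $1/2$, by the exponent, and by the index, respectively \cite{Fo,HLT}. We may thus pass to finite index subgroups, and we assume from now on that for some $\alpha>0$,
\begin{equation}\label{lazy}\mu_k(s)\ge\alpha\quad\text{for all } s\in S\text{ and all large } k.\end{equation}
All estimates below hold for $\mu$, and for $\mu_k$ with $k$ large. The positive constants $C,c$ may change from line to line, but do not depend on $k$ or on time parameters.

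\begin{lem}\label{anti}
\begin{enumerate}
\item If $G$ acts transitively on an infinite set, then $\P(w_n^{-1}x=y)\le Cn^{-1/2}$ for all $x,y$, where $C$ depends only on $\alpha$.
\item Let $\phi:G\to\R^p$ be a homomorphism whose image spans $\R^p$. For any box $B$ with sides $l_1,\dots,l_p\ge1$, we have $\P(\phi(w_n)\in B)\le Cl_1\cdots l_p\,n^{-p/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1) the chain has holding probability at least $\alpha$ and preserves counting measure, and the flow out of any non-empty finite set is at least $\alpha$. The bound is then a case of \cite[Theorem 2]{MP}. For (2), choose $s_1,\dots,s_p\in S$ with independent images. Write $\mu_k$ as a mixture in which each $(\delta_e+\delta_{s_i})/2$ has weight $\alpha/p$. Condition on the components used and on the steps from the remaining component. Outside an exponentially unlikely event, $\phi(w_n)$ is then a translate of $\sum_iZ_i\phi(s_i)$, where the $Z_i$ are independent binomials with at least $cn$ trials.
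\end{proof}

\subsection{Heights}
The following construction is a special case of Moriwaki's heights \cite{Mo}.

\begin{lem}\label{height}
Let $K$ be an infinite finitely generated field. There is a measure space of absolute values $|\cdot|_\omega$ on $K$, in which the archimedean ones have finite measure, with the following properties. Put $\hgt F=\int\log^+|F|_\omega\,d\omega$.
\begin{enumerate}
\item For $F\ne0$, the function $\log|F|_\omega$ is integrable and has integral $0$.
\item Only finitely many elements have height below a given bound.
\item For any finitely generated subring $R$ and any absolute value $|\cdot|$ on $K$, we have $\log|F|\le C(1+\hgt F)$ for all $F\in R$.
\end{enumerate}
\end{lem}
\begin{proof}
The field $K$ is finite over the fraction field $K_0$ of $\mathcal O=\Z[x_1,\dots,x_t]$ or $\mathbb F_p[x_1,\dots,x_t]$. In characteristic zero, let $m(P)$ be the mean of $\log|P|$ on the torus $|x_1|=\dots=|x_t|=e$. In characteristic $p$, let $m(P)=\deg P$. Give mass one to the absolute value $\exp(-m(P)\operatorname{ord}_P)$ for each prime $P$ of $\mathcal O$. Add the generic points of the torus with Haar measure in the first case, and $\exp(\deg)$ with mass one in the second. Unique factorization gives (1) on $K_0$, and $\hgt(P/Q)\ge\max(m(P),m(Q))$ for coprime $P,Q$. By Mahler's inequalities, $\deg P\le m(P)$, and in characteristic zero the coefficients of $P$ are at most $e^{Cm(P)}$.

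Share the mass of each absolute value equally among the embeddings of $K$ in an algebraic closure of the corresponding completion of $K_0$. Taking norms gives (1). The coefficients of the characteristic polynomial of $F$ over $K_0$ have height at most $C(1+\hgt F)$, which gives (2). If $F\in R$, they lie in $\mathcal O[1/q]$ for a fixed $q$. Their denominators are then products of at most $C(1+\hgt F)$ prime factors of $q$. So their absolute values are at most $e^{C(1+\hgt F)}$, and (3) follows.
\end{proof}

On vectors we use the Euclidean norm for archimedean $\omega$ and the maximum norm otherwise. On matrices we use operator norms. In both cases we put $\hgt=\int\log^+\|\cdot\|_\omega\,d\omega$. A bounded number of field operations on elements of height at most $H$ produces elements of height at most $C(H+1)$. This applies in particular to Cramer's rule.

\section{The entropy of an abelian extension}\label{s3}
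Let $A$ be an abelian normal subgroup of $G$, written additively, and denote by bars the projections to $G/A$. Fix $t_0\ge1$, a finite set $E\subseteq G$, and a section of $G\to G/A$. Let the increments $g_i$ have law $\mu^{*t_0}$. We define the \emph{environment} $Y=(Y_i)$ by $Y_i=(0,\bar g_i)$ if $g_i\in E$, and $Y_i=(1,g_i)$ otherwise.

Write $g_i=U_i\tilde g_i$, where $\tilde g_i$ is the chosen lift of $\bar g_i$ in the first case and $\tilde g_i=g_i$ in the second. The $U_i$ take values in a fixed finite subset of $A$, and are independent given $Y$. Put
\[X_i=\bar g_1\cdots\bar g_i,\qquad F_I=\sum_{i\in I}X_{i-1}\cdot U_i,\qquad \bar H_n=H(F_{[1,n]}\mid Y),\qquad\bar h=\lim_n\frac{\bar H_n}n=\inf_n\frac{\bar H_n}n.\]
Then $w_n=F_{[1,n]}\,\tilde g_1\cdots\tilde g_n$, so $\bar H_n=H(w_n\mid Y)$. Given $Y$, the sum $F_I$ takes at most $C^{|I|}$ values. Hence $\bar H_n(\mu_k)\to\bar H_n(\mu)$ for each $n$.

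\begin{lem}\label{sup}
We have $h(\mu)-h(\bar\mu)=\sup_{t_0,E}\bar h(\mu)/t_0$.
\end{lem}
\begin{proof}
Since $H(X_n)+\bar H_n\le H(w_n)\le nH(Y_1)+\bar H_n$, we have
\[h(\mu)-H(Y_1)/t_0\le\bar h/t_0\le h(\mu)-h(\bar\mu).\]
As $E$ increases to $G$, $H(Y_1)$ tends to $H(\bar\mu^{*t_0})$. Now let $t_0\to\infty$.
\end{proof}

Most of the paper is devoted to the following statement.

\begin{prop}\label{layer}
Suppose that $A\ne0$ embeds equivariantly in an irreducible representation $\tau:G\to\GL(V)$ over an algebraically closed field, and that $\tau(G)$ has connected Zariski closure. Then $\liminf_k\bar h(\mu_k)\ge\bar h(\mu)$ for all $t_0$ and $E$.
\end{prop}

Here $A$ spans $V$, so $\tau$ factors through $G/A$. Replacing $\mu_k$ by $\mu_k^{*t_0}$, we may assume that $t_0=1$. We have $2\bar H_n-\bar H_{2n}=H(F_{[1,n]}\mid F_{[1,2n]},Y)$, and therefore
\begin{equation}\label{tele}
\frac{\bar H_N}N-\bar h=\sum_{n=N,2N,4N,\dots}\frac{H(F_{[1,n]}\mid F_{[1,2n]},Y)}{2n}.
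\end{equation}
The same identity relates $H(w_N)/N-h$ to $H(w_n\mid w_{2n})$.

\section{Products of random matrices at all places}\label{s4}
In this section $K$ is an infinite finitely generated field, and $\tau:G\to\GL_m(K)$ has an image with connected Zariski closure. We enlarge $K$ so that the composition factors of the finitely many representations that we use are absolutely irreducible. We write $\|g\|_\omega$ for $\|\tau(g)\|_\omega$. We denote by $s_\omega\ge0$ an integrable function, at least $1$ at archimedean places, that bounds the logarithms of the norms of $\tau(S)$ and of finitely many other fixed vectors and matrices.

\subsection{Escape from subspaces}
The first lemma is a probabilistic form of the escape argument of \cite{EMO}.

\begin{lem}\label{escape}
Let $\mathcal A$ be the linear span of $\tau(G)$. Then $\dim\mathcal A$ independent copies of $\tau(w_n)$ span $\mathcal A$ with probability at least $1-Cn^{-c}$. The same holds for $\tau(w_n^{-1})$.
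\end{lem}
\begin{proof}
Let $p_j(n)$ be the supremum of $\P(\tau(w_n)\in W)$ over proper subspaces $W\subset\mathcal A$ of dimension at most $j$. It is non-increasing in $n$, and $p_0=0$. A proper subspace that is invariant under left multiplication contains no element of $\tau(G)$. Any other subspace has an infinite orbit, by connectedness. Let $g,g',g''$ be independent copies of $\tau(w_n)$. By the Cauchy--Schwarz inequality and Lemma \ref{anti}(1),
\[\P(gg''\in W)^2\le\P(g''\in g^{-1}W\cap g'^{-1}W)\le p_{j-1}(n)+Cn^{-1/2}.\]
By induction, $p_j(n)\le Cn^{-c}$. Apply this to each copy and the span of the previous ones. For inverses, use the reflected measure.
\end{proof}

\subsection{A uniform law of large numbers}
Put $L_n(\omega)=\E\log\|w_n\|_\omega$ and $\lambda_\omega=\lim L_n(\omega)/n=\inf L_n(\omega)/n$. These depend on $k$, and $|\lambda_\omega|\le Cs_\omega$.

\begin{prop}\label{lln}
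We have $\displaystyle\E\int\max_{0\le i\le j\le n}\big|\log\|w_i^{-1}w_j\|_\omega-(j-i)\lambda_\omega\big|\,d\omega\le Cn^{1-c}$.
\end{prop}
\begin{proof}
\emph{Step 1: the mean, for irreducible $\tau$.} Put $D=m^2$ and $\ell=\lceil\sqrt n\rceil$. Let $a,b$ be copies of $w_n$ and $f_1,\dots,f_D$ be copies of $w_\ell$, all independent. Define
\[\zeta_l(\omega)=\log\|a\|_\omega+\log\|b\|_\omega+s_\omega|f_l|-\log\|af_lb\|_\omega,\]
so that $0\le\zeta_l\le2s_\omega(|a|+|f_l|)$. By Burnside's theorem, $\mathcal A$ is the full matrix algebra. Suppose that the $\tau(f_l)$ span it, and let $\Theta\neq0$ be their determinant in the basis of matrix units $E_{pq}$. We have $\|a\|_\omega\|b\|_\omega\le e^{Cs_\omega}\max_{p,q}\|\tau(a)E_{pq}\tau(b)\|_\omega$. Expanding $E_{pq}$ by Cramer's rule gives
\[\min_l\zeta_l(\omega)\le Cs_\omega\Big(1+\sum_l|f_l|\Big)-\log|\Theta|_\omega.\]
The last term has integral zero. Using Lemma \ref{escape} for the remaining event, we find that $\varphi=\E\min_l\zeta_l$ satisfies $\int\varphi\,d\omega\le Cn^{1-c_0}$ for some $c_0>0$.

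Given $a$ and $b$, the $\zeta_l$ are independent and identically distributed. So $\P(\zeta_1>y)^D\le\varphi/y$, and the Cauchy--Schwarz inequality gives $\E\zeta_1\le y+Cs_\omega n(\varphi/y)^{1/2D}$. Take $y=s_\omega n^{1-c_0/2}$; where $s_\omega=0$ we have $\zeta_1=0$. H\"older's inequality gives $\int\E\zeta_1\,d\omega\le Cn^{1-c}$. Since $L_{2n}+Cs_\omega\ell\ge L_{2n+\ell}\ge2L_n-\E\zeta_1$, we get $\int(2L_n-L_{2n})\,d\omega\le Cn^{1-c}$. Summing over dyadic scales,
\[\int(L_n-n\lambda_\omega)\,d\omega\le Cn^{1-c}.\]

\emph{Step 2: upper deviations.} Let $\Gamma_n(\omega)\ge0$ be the maximum in the statement, without the absolute value. Suppose first that $\tau$ is irreducible, and cut time into intervals of length $\ell$. By submultiplicativity, $\Gamma_n$ is at most the sum of three terms. The first is $(n/\ell)(L_\ell-\ell\lambda_\omega)$. The second is twice the largest centered partial sum of the logarithmic norms over these intervals. The third is $Cs_\omega$ times the sum of $\ell$ and the largest total word length in an interval. The last two have expectation at most $Cs_\omega n^{3/4}$. Hence $\E\int\Gamma_n\,d\omega\le Cn^{1-c}$.

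In general we make $\tau$ block triangular. This changes logarithmic norms by at most $Cs_\omega$. Each block of $\tau(w_i^{-1}w_j)$ is a sum of at most $Cn^m$ terms. Each term consists of at most $m$ products taken in diagonal blocks, separated by single increments. The exponents of the diagonal blocks are at most $\lambda_\omega$. So $\Gamma_n$ is at most $m$ times the largest corresponding quantity for a diagonal block, plus $Cs_\omega(1+\log n+\max_{i\le n}|g_i|)$. The same bound follows.

\emph{Step 3: lower deviations.} Put $Z=\log\|w_n\|_\omega-n\lambda_\omega$. Submultiplicativity gives $\log\|w_i^{-1}w_j\|_\omega-(j-i)\lambda_\omega\ge Z-2\Gamma_n$. As $\E Z\ge0$, we have $\E Z^-\le\E Z^+\le\E\Gamma_n$.
\end{proof}

The next lemma is a finite form of Lyapunov regularity; compare \cite{Ka}.

\begin{lem}\label{straight}
Fix $\omega$, and put $\epsilon=1$ if it is archimedean and $\epsilon=0$ otherwise. Let $y_0=1,y_1,\dots,y_n$ be invertible $m\times m$ matrices. Suppose that for some reals $\sigma_0=0,\sigma_1,\dots,\sigma_m$,
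\[\big|\log\|{\wedge^p}(y_i^{-1}y_j)\|-(j-i)\sigma_p\big|\le\Delta\qquad\text{for all } i\le j\text{ and all } p.\]
There is an isometry $\kappa$, depending only on $y_n$, such that for all $i$ and all vectors $v\ne0$,
\[\Big|\log\|y_i^{-1}\kappa v\|-\log\max_pe^{-i(\sigma_p-\sigma_{p-1})}|v_p|\Big|\le C(\Delta+\epsilon).\]
\end{lem}
\begin{proof}
Over the completion of $K$ (over $\C$ if $\epsilon=1$), write $y_n=\kappa B\kappa'$. Here $\kappa,\kappa'$ are isometries, and $B$ is diagonal with non-increasing absolute values. We may assume that $\kappa=1$. Write $y_i=TN\kappa''$, where $T=\operatorname{diag}(t_p)$, $N$ is unipotent upper triangular, and $\kappa''$ is an isometry. Applying $y_i^{-1}=(y_i^{-1}y_n)y_n^{-1}$ to $e_1\wedge\dots\wedge e_p$ gives
\[|t_1\cdots t_p|^{-1}\le\|{\wedge^p}(y_i^{-1}y_n)\|\big/\|{\wedge^p}y_n\|\le e^{2\Delta-i\sigma_p}.\]
For $l\ge p$, the minor of $TN$ with rows $1,\dots,p$ and columns $1,\dots,p-1,l$ is $t_1\cdots t_pN_{pl}$. Its absolute value is at most $e^{i\sigma_p+\Delta}$. Hence $|N_{pl}|\le e^{3\Delta}$, and $\log|t_p|$ is within $3\Delta$ of $i(\sigma_p-\sigma_{p-1})$. Finally, $\|y_i^{-1}v\|=\|N^{-1}T^{-1}v\|$.
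\end{proof}

\subsection{Growth of heights}
\begin{lem}\label{grow}
If $\tau$ is irreducible and $m\ge2$, then $\P(\hgt\tau(w_n)\le cn)\le Cn^{-c}$.
\end{lem}
\begin{proof}
Put $\bar\lambda=\int\lambda_\omega^+\,d\omega$. Proposition \ref{lln} gives $\E|\hgt\tau(w_n)-n\bar\lambda|\le Cn^{1-c}$. In particular $\bar\lambda(\mu_k)\to\bar\lambda(\mu)$, and it suffices to show that $\bar\lambda(\mu)>0$.

Consider the characteristic polynomial of conjugation by $\tau(g)$ on matrices. If it took finitely many values, it would be constant by connectedness. Then $\tau(G)$ would be solvable by Kolchin's theorem, and reducible by the Lie--Kolchin theorem. So one of its coefficients takes infinitely many values. An infinite subset of a finitely generated domain is unbounded under some embedding in a local field \cite[Lemma 2.1]{BG}. Over this field, $\tau(G)$ is strongly irreducible and has unbounded image in $\mathrm{PGL}_m$. Under these two conditions and a finite first moment, Furstenberg's theorem states that $\E\log(\|\tau(w_n)\|^m/|\det\tau(w_n)|)$ grows linearly; see \cite[Chapter 4]{BQ} for arbitrary local fields. By Lemma \ref{height}(3), so does $\E\hgt\tau(w_n)$.
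\end{proof}

\begin{prop}\label{gap}
Suppose that $W=K^m$ has no invariant line, and fix $0<\theta<1$. With probability at least $1-C\ell^{-c}$, no non-zero $v\in W$ satisfies $\hgt(w_{j\ell}^{-1}v)\le\ell^\theta$ for all $0\le j\le m$.
\end{prop}
\begin{proof}
Put $H=\ell^\theta$. We first show that for any fixed $C_1$ and any given $v\ne0$ with $\hgt v\le H$,
\begin{equation}\label{fixed}\P\big(\hgt(w_\ell^{-1}v)\le C_1H\big)\le C\ell^{-c}.\end{equation}
Fix a decomposition of the socle of $W$ into simple modules $W_i$, all of dimension at least two. Fix also bases of $\mathcal A$ and of its radical. Let $x$ be a longest product of basis elements of the radical with $xv\ne0$. Then $xv$ lies in the socle, and $x$ belongs to a fixed finite set. As $x'$ runs over the basis of $\mathcal A$, the vectors $x'xv$ project to a spanning set of some $W_i$.

Write $w_\ell=fb$, where $f$ consists of the first $\lceil\sqrt H\rceil$ increments. Let $f_1,\dots,f_D$ be independent copies of $f$, independent of $b$, where $D=\dim\mathcal A$. With probability at least $1-C\ell^{-c}$, the $\tau(f_l^{-1})$ span $\mathcal A$ and $\sum_l|f_l|\le H$. Suppose that in addition $\hgt(b^{-1}f_l^{-1}v)\le C_1H$ for all $l$. By Cramer's rule, all vectors $x'xv$ and $b^{-1}x'xv$ then have height at most $CH$. Hence so does the matrix of $b$ on $W_i$. By Lemma \ref{grow}, this has probability at most $C\ell^{-c}$. By Jensen's inequality, the $D$-th power of the left side of \eqref{fixed} is at most $C\ell^{-c}$. This proves \eqref{fixed}.

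Let $\Sigma_j$ be the set of $v$ with $\hgt(w_{i\ell}^{-1}v)\le H$ for all $i\le j$. If $\Sigma_m\ne\{0\}$, then $\Sigma_j$ and $\Sigma_{j+1}$ have the same non-zero span for some $j<m$. Choose $0\neq v\in\Sigma_j$ as a function of the first $j\ell$ increments. It is a combination of independent vectors of $\Sigma_{j+1}$, with coefficients of height at most $CH$. So $\hgt(w_{(j+1)\ell}^{-1}v)\le C_1H$ for a suitable constant $C_1$. Now apply \eqref{fixed} to $w_{j\ell}^{-1}v$ and the next $\ell$ increments.
\end{proof}

\section{Entropy estimates in dimension at least two}\label{s5}
Let $\tau$ be as in Section \ref{s4}, irreducible and of dimension $m\ge2$. Put $y_i=\tau(w_i)$ for $i\le2n$. Let $\Delta_\omega$ be the largest deviation in Proposition \ref{lln}, up to time $2n$, over all exterior powers of $\tau$. Call the trajectory \emph{regular} if $\int\Delta_\omega\,d\omega\le n^{1-c_1}$. For small $c_1>0$ this fails with probability at most $Cn^{-c}$. Put $\ell=\lceil n^{1-c_1/2}\rceil$, and fix $\theta<1$ with $\ell^\theta\ge n^{1-3c_1/4}$. We may assume that $n$ is large. The \emph{window} is the time interval $(n,n+m^2\ell]$.

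\begin{prop}\label{irred}
We have $H(y_n\mid y_{2n})\le Cn^{1-c}$.
\end{prop}
\begin{proof}
Let $W$ be the quotient of $\End(K^m)$ by the scalars, with the conjugation action. It has no invariant line. Indeed, a matrix spanning such a line commutes with the second derived subgroup of $\tau(G)$. The Zariski closure of $\tau(G)$ is connected and reductive, so this subgroup is still absolutely irreducible, and the matrix is scalar.

Call a trajectory \emph{typical} if it is regular and its increments in the window satisfy the conclusion of Proposition \ref{gap} for $W$. Consider two typical trajectories $(y_i)$ and $(y_i')$, with the same endpoint and the same increments in the window. Lemma \ref{straight} applies to both with the same $\kappa$. So $\hgt(y_i^{-1}y_i')\le Cn^{1-c_1}$ for all $i$. For $i$ in the window, $y_i^{-1}y_i'$ is the conjugate of $y_n^{-1}y_n'$ by $y_n^{-1}y_i$. Hence $y_n^{-1}y_n'$ is scalar.

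Thus for a typical trajectory, $y_n$ is determined up to $m$ choices by $y_{2n}$, $\det y_n$, and the increments in the window. The last two have entropy at most $C\log n$ and $C\ell$. The atypical event contributes at most $C+C\,\E(|w_n|;\text{atypical})\le Cn^{1-c}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{layer} when $\dim V\ge2$]
Choose $K$ so that the values of $U_i$ lie in $K^m$. The matrices $y_i$ are determined by $Y$. Suppose that they form a regular trajectory, and that the increments in the window satisfy the conclusion of Proposition \ref{gap} for $K^m$. We claim that $F_{[1,n]}$ is determined by $F_{[1,2n]}$, $Y$, and the $U_i$ in the window.

The difference of two candidates can be written as
\[F=\sum_{j<n}y_ju_j=\sum_{n+m^2\ell\le j<2n}y_ju_j',\]
where the $u_j,u_j'$ belong to a fixed finite set. Fix $\omega$ and $n\le i\le n+m^2\ell$, and apply Lemma \ref{straight}. We estimate the $p$-th coordinate of $\kappa^{-1}F$ using the first sum if $\sigma_p\ge\sigma_{p-1}$, and using the second sum otherwise. This gives $\log\|y_i^{-1}F\|_\omega\le C(\Delta_\omega+s_\omega\log n)$. So $\hgt(y_i^{-1}F)\le\ell^\theta$ for all these $i$, and $F=0$.

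It follows that $H(F_{[1,n]}\mid F_{[1,2n]},Y)\le Cn^{1-c}$. By \eqref{tele}, $\bar H_N/N$ converges to $\bar h$ uniformly in $k$, which gives the conclusion.
\end{proof}

\section{Extensions by a character}\label{s6}
We now assume that $\dim V=1$. Put $\Lambda=\tau(G)$, and let $K$ be the field generated by $\Lambda$. Let $t$ be its transcendence degree over the prime field, and choose a transcendence basis $x_1,\dots,x_t\in\Lambda$. We regard $X_i$ as a random walk on $\Lambda$. The values of $U_i$ span a finite-dimensional $K$-vector space, which we identify with $K^D$. Let $\mathcal U\subset K$ be a finite set containing $1$ and the coordinates of these values and of their differences.

Fix a norm on $\Lambda\otimes\R$, and write $|v|$ for the norm of the image of $v\in\Lambda$. Let $\xi_k\in\Lambda\otimes\R$ be the mean of $X_1$ under $\mu_k$. Put $\delta_k=|\xi_k|$ and $\delta=\lim\delta_k$.

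\subsection{Characters with a drift}
\begin{lem}\label{drift}
If $\delta_k>0$, then $\bar H_N(\mu_k)/N-\bar h(\mu_k)\le C/(\delta_k\sqrt N)$.
\end{lem}
\begin{proof}
Extend $v\mapsto\log|v|_\omega$ to a linear form $u_\omega$ on $\Lambda\otimes\R$. Then $\int u_\omega\,d\omega=0$. The seminorm $\int|u_\omega(\cdot)|\,d\omega$ has finitely many lattice points in each ball, by Lemma \ref{height}(2), so it is a norm. Put $a_\omega=u_\omega(\xi_k)$, so that $\int a_\omega^-\,d\omega\ge c\delta_k$. Put $\Delta=\max_{i\le2n}|X_i-i\xi_k|$, computed in $\Lambda\otimes\R$. Then $\E\Delta\le C\sqrt n$.

Suppose that $0\ne F=\sum_{j<n}X_ju_j=\sum_{n+L\le j<2n}X_ju_j'$, with $u_j,u_j'\in\mathcal U$. Use the first sum when $a_\omega\ge0$, and the second otherwise. For a fixed integrable function $s_\omega$, we get
\[\log|F|_\omega\le na_\omega-La_\omega^-+s_\omega(\Delta+\log2n).\]
Integrating gives $L\le C(\Delta+\log2n)/\delta_k$. Let $L$ be the first integer above this bound; it is a function of $Y$. Then $F_{[1,n]}$ is determined by $F_{[1,2n]}$, $Y$, and the $U_i$ with $n<i\le n+L$. Hence $H(F_{[1,n]}\mid F_{[1,2n]},Y)\le C\sqrt n/\delta_k$, and we conclude by \eqref{tele}.
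\end{proof}

This proves Proposition \ref{layer} when $\delta>0$. From now on we assume that $\delta=0$.

\subsection{Layers with no entropy}
For $R\ge1$, let $\cB_R$ be the set of sums of at most $e^R$ terms $vu$, with $v\in\Lambda$, $|v|\le R$ and $u\in\mathcal U$. Fix a basis of $K$ over the field $K_0$ generated by $x_1,\dots,x_t$. Let $q$ be a common denominator of the multiplication matrices of $\mathcal U$ and of a finite symmetric generating set of $\Lambda$. The matrices of the elements of $\cB_R$ have the common denominator $q^{\lceil CR\rceil}$. Their numerators have degree at most $CR$ and, in characteristic zero, integer coefficients bounded by $e^{CR}$. Thus:
\begin{enumerate}
\item[(B1)] $\cB_R$ spans a space of dimension at most $CR^t$ over the prime field.
\item[(B2)] In characteristic zero, $|\cB_R|\le\exp(CR^{t+1})$.
\item[(B3)] In characteristic zero, each $F\in\cB_R$ satisfies a non-trivial equation $\sum_{l\le C}P_lF^l=0$, where the $P_l\in\Z[x_1,\dots,x_t]$ have degree at most $CR$ and coefficients bounded by $e^{CR}$.
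\end{enumerate}
Let $\varrho_n$ be the dimension of the span of $X_0,\dots,X_{n-1}$ over the prime field. The next proof is the cautiousness argument of \cite{EF}.

\begin{lem}\label{zero}
If $t\le2$, then $\E_\mu\varrho_n=o(n)$. Moreover, $\bar h(\mu)=0$ if $t\le1$, if $t=2$ and the characteristic is positive, or if $\Lambda$ has rank at most $2$.
\end{lem}
\begin{proof}
Both $\varrho_n$ and $H(F_{[1,n]}\mid Y=y)$ are subadditive functions of the environment, bounded by $Cn$. By Kingman's theorem, after division by $n$ they converge to constants, almost surely and in mean. By Donsker's theorem, for each $\varepsilon>0$ the event $\max_{i\le n}|X_i|\le\varepsilon\sqrt n$ has probability bounded away from zero for large $n$. On this event, (B1) gives $\varrho_n\le C\varepsilon^2n$ if $t\le2$. Likewise, (B2) bounds the entropy by $C\varepsilon^2n$ if $t\le1$ in characteristic zero. So the respective constants vanish. In positive characteristic, $\bar H_n\le C\,\E\varrho_n$.

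If the rank is at most $2$, the walk $X_i$ is recurrent, so its range $r_n$ satisfies $\E r_n=o(n)$. The sum of the $U_i$ over $j$ visits to a point takes at most $(1+j)^C$ values. By concavity, $\bar H_n\le C\,\E[r_n\log(1+n/r_n)]=o(n)$.
\end{proof}

In these cases Proposition \ref{layer} is trivial.

\subsection{Valuations and protected pairs}
Let $\nu$ be a valuation on $K$, trivial on the prime field. Extend it to $K^D$ by taking the minimum over coordinates. Write $V_{\ge b}=\{\nu\ge b\}$ and $V_{>b}=\{\nu>b\}$; these are additive subgroups.

Let $\Phi_j$ be finitely many independent, finitely supported random variables in $K^D$. Let $\mathcal S_j$ be the set of differences of two values of $\Phi_j$. Put
\[\mathcal P_j=\nu(\mathcal S_j\setminus\{0\}),\qquad e_j(b)=H(\Phi_j+V_{>b}\mid\Phi_j+V_{\ge b}).\]
Then $e_j$ is supported on $\mathcal P_j$, and $\sum_be_j(b)=H(\Phi_j)$. Call $(j,b)$ \emph{protected} if there is no relation $\sum_l\Psi_l=0$ with $\Psi_l\in\mathcal S_l\cap V_{\ge b}$ for all $l$, and $\nu(\Psi_j)=b$.

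\begin{lem}\label{prot}
We have $H(\sum_j\Phi_j)\ge\sum_{(j,b)\text{ protected}}e_j(b)$.
\end{lem}
\begin{proof}
Let $\mathcal G_b$ and $\mathcal G_b^+$ be generated by all the cosets $\Phi_l+V_{\ge b}$, and by all the cosets $\Phi_l+V_{>b}$, respectively. Put $\Phi=\sum_j\Phi_j$. The chain rule for mutual information gives $H(\Phi)=\sum_bI(\Phi;\mathcal G_b^+\mid\mathcal G_b)$, where $b$ runs over $\bigcup_l\mathcal P_l$. Given $\mathcal G_b$, the sum $\Phi$ determines $\Phi_j+V_{>b}$ for each protected $(j,b)$. These cosets are conditionally independent, with conditional entropies $e_j(b)$.
\end{proof}

Fix $\eta>0$ and a large $N$, and put $N'=N-\lceil\eta N\rceil$. For $0\le j<n$, the \emph{$j$-th block} is the time interval $(jN,jN+N']$. The intervals between blocks are \emph{gaps}. Put $v_j=X_{jN}$, and let $\Phi_j$ be the sum $F_I$ over the $j$-th block. We apply Lemma \ref{prot} conditionally on $Y$. Omitting independent summands does not increase entropy. So we may omit the gaps, and any set of blocks determined by $Y$.

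We have $\sum_be_j(b)\le CN$, and this sum has expectation $\bar H_{N'}$. Elements with distinct valuations are linearly independent over the prime field. So $|\mathcal P_j|$ is at most $C$ times a copy of $\varrho_N$. Finally, condition on the environment inside all blocks. The sets $\mathcal P_j-\nu(v_j)$ are then fixed, while $\nu(v_l)-\nu(v_j)$ is shifted by the increments of $|l-j|$ independent gaps. If $\nu(\Lambda)$ has rank at least $p$, Lemma \ref{anti}(2) therefore gives
\begin{equation}\label{coll}
\E\sum_{b\in\mathcal P_l}e_j(b)\le CN\,\E\varrho_N\,(|l-j|\eta N)^{-p/2}\qquad(l\ne j).
\end{equation}

\begin{proof}[Proof of Proposition \ref{layer} when $t\ge3$]
Extend the lexicographic valuation of $K_0$ to $K$. Then $\nu(\Lambda)$ has rank at least $3$. The pair $(j,b)$ is protected whenever $b\notin\mathcal P_l$ for all $l\ne j$. Sum \eqref{coll} over $l$, use $\varrho_N\le N$, and let $n\to\infty$. This gives
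\[\bar h(\mu_k)\ge\bar H_{N'}(\mu_k)/N-C\eta^{-3/2}N^{-1/2}.\]
Now let $k\to\infty$, then $N\to\infty$, and then $\eta\to0$.
\end{proof}

\section{Transcendence degree two in characteristic zero}\label{s7}
In the remaining case, $K$ has characteristic zero, $t=2$, $\delta=0$, and $\Lambda$ has rank at least $3$.

\subsection{Expansions at infinity}
Let $\C\{z\}$ be the ring of convergent power series in $z=(z_1,z_2)$. The following is the classical Abhyankar--Jung argument.

\begin{lem}\label{cusp}
The field $K$ embeds in the fraction field of $\C\{z\}$ so that $x_1,x_2$ are monomials with coefficient one and independent exponents, and each non-zero element of $\Lambda\cup\mathcal U$ is a Laurent monomial times a unit.
\end{lem}
\begin{proof}
Consider the minimal polynomials over $\Z[x_1,x_2]$ of a non-zero primitive element of $K/K_0$, of generators of $\Lambda$, and of the non-zero elements of $\mathcal U$. Let $P$ be the product of their discriminants and their leading and constant coefficients. Substitute $x_1=y_1y_2^a$ and $x_2=y_2$, with $a>\deg P$. Then $P$ becomes a monomial times a unit.

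The primitive element thus defines a finite unramified covering of a product of two small punctured discs. This covering splits after a substitution $y_i=z_i^{a'}$. A branch gives an embedding of $K$ in the meromorphic functions on this product. For each of our elements $f$, both $f$ and $1/f$ become bounded near the origin after multiplication by a monomial. They then extend holomorphically. A divisor of a monomial in $\C\{z\}$ is a monomial times a unit.
\end{proof}

Write $\deg a=a_1+a_2$ and $|a|=|a_1|+|a_2|$ for $a\in\Z^2$. Order $\Z^2$ by degree, and then lexicographically. Let $\nu(F)$ be the least exponent of a series $F$, and let $\lc(F)$ be its coefficient. Each $v\in\Lambda$ can be written as
\[v=\lc(v)\,z^{\pi(v)}e^{f_v},\qquad f_v(0)=0,\]
where $\lc$, $\pi$ and $v\mapsto f_v$ are homomorphisms, and $\pi$ has rank $2$. Unless all $f_v$ vanish, a further substitution $z_1\mapsto z_1z_2^a$ lets us assume that
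\[f_v=z^\beta(\gamma(v)+h_v),\qquad h_v(0)=0,\]
with $\beta\ne0$ and a non-zero homomorphism $\gamma:\Lambda\to\C$. Since $\gamma(x_1)=\gamma(x_2)=0$, it does not vanish on $\ker\pi$.

\begin{lem}\label{size}
There is $\rho_0>0$ such that every non-zero $F\in\cB_R$ has the following properties.
\begin{enumerate}
\item It is supported in $\{a_1,a_2\ge-CR\}$, and $\sum_a|F_a|\rho_0^{\deg a}\le e^{CR}$.
\item We have $|\nu(F)|\le CR$. The number $\lc(F)$ is algebraic, and $|\log|\lc(F)|_*|\le CR$ for any fixed absolute value $|\cdot|_*$ on $\overline{\mathbb Q}$.
\end{enumerate}
\end{lem}
\begin{proof}
Item (1) follows from the expansions of $v$ and of $\mathcal U$. For (2), consider the terms of least valuation in the equation of (B3). There are at least two of them, which bounds $\nu(F)$. Their leading coefficients give a non-trivial equation for $\lc(F)$, with integer coefficients bounded by $e^{CR}$.
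\end{proof}

We now define a homomorphism $\gamma_0:\Lambda\to\R$ that does not vanish on $\ker\pi$.
\begin{itemize}
\item \emph{Case A: $\lc(\ker\pi)$ is infinite.} By Kronecker's theorem we can take $\gamma_0=\log|\lc|_*$, for a suitable absolute value.
\item \emph{Case B: $\lc(\ker\pi)$ is finite.} As $\ker\pi$ is infinite, some $f_v$ is non-zero. We take for $\gamma_0$ the real or the imaginary part of $\gamma$. In this case $|\lc(v)|\le e^{C|\pi(v)|}$.
\end{itemize}

\subsection{Rational approximation of an exponential}
Assume that we are in Case B. Put $d=\deg\beta$, and define
\[o(a)=\deg a+\frac{|\beta_2a_1-\beta_1a_2|}{2d},\qquad\|F\|_r=\sum_a|F_a|r^{o(a)}\quad(0<r\le1).\]
The second term of $o$ localizes the norm in the direction transverse to $\beta$. The region $\{\deg a\ge-L,\ o(a)\le L\}$ is contained in $\{|a|\le CL\}$. We have $o(a+\beta)=o(a)+d$, and $o(a+a')\ge o(a)+\frac12\deg a'$ for $a'\in\Z_{\ge0}^2$. So multiplication by $z^\beta$ scales the norm by exactly $r^d$. For small $r$, multiplication by $h_v$ has norm at most $C|v|r^{1/2}$, and multiplication by $f_v$ has norm at most $C|v|r^d$. Let $\cD=z_1\partial_1+z_2\partial_2$.

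\begin{lem}\label{pade}
There are constants $\kappa_0,C_0,C$, depending only on $d$, with the following property. Let $L\ge1$ be an integer, let $f=z^\beta(\gamma+h)$ with $\gamma\in\C$, and write $\cD f=z^\beta(d\gamma+\tilde h)$. Suppose that $|\gamma|r^d=\kappa_0L$ and $100r\le1$. Suppose also that multiplication by $h$ and by $\tilde h$ has norm at most $|\gamma|/2$ at all radii up to $100r$. If $P,Q$ are supported in $\{\deg a\ge-L,\ o(a)\le L\}$, then $\Xi=P+e^fQ$ satisfies
\[\sum_{o(a)\le C_0L}|\Xi_a|r^{o(a)}\ge e^{-CL}\|P\|_r.\]
\end{lem}
\begin{proof}
All series below are supported in $\{\deg a\ge-L\}$. On such series, $[F]_\rho=\rho^L\|F\|_{\rho r}$ is non-decreasing for $1\le\rho\le100$. Put $\kappa=\kappa_0L$ and $C_1=2d\,100^d$. Multiplication by $f$ or by $\cD f$ has norm at most $C_1\kappa$ for each $[\cdot]_\rho$, and $[(\cD f)F]_1\ge\frac\kappa2[F]_1$. For $|j|\le L$, the operator $\cD-j$ multiplies $F_a$ by a number of modulus at most $x+2L$, where $x=o(a)+L\ge0$. Hence, for any $y\ge0$,
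\begin{equation}\label{cauchy}
[(\cD-j)F]_\rho\le2L[F]_{\rho e^{1/L}},\qquad[(\cD-j)F]_1\le(y+2L)\big([F]_1+2^{-y}[F]_2\big).
\end{equation}

Put $Q_0=Q$ and $Q_{n+1}=(\cD+\cD f-(n-L))Q_n$ for $0\le n\le2L$. Apply the first inequality of \eqref{cauchy} at radii decreasing from $2e^3<50$. For $\kappa_0\ge1$ this gives $[Q_n]_2\le(2C_1\kappa)^n50^{2L}[Q]_1$. Define $C_2$ by $2^{C_2}=(8C_1)^350^2$, and put $\kappa_0=8(C_2+2)$. We claim that
\[[Q_n]_1\ge(\kappa/4)^n[Q]_1\qquad(0\le n\le2L+1).\]
If this holds for $n$, then $[Q_n]_2\le2^{C_2L}[Q_n]_1$. The second inequality of \eqref{cauchy}, with $y=C_2L$, gives $[(\cD-j)Q_n]_1\le\frac\kappa4[Q_n]_1$. The claim for $n+1$ follows.

The operator $\prod_{|j|\le L}(\cD-j)$ annihilates $P$. So $Q_{2L+1}=e^{-f}\prod_{|j|\le L}(\cD-j)\,\Xi$. Using \eqref{cauchy} and $\kappa/4\ge2L$, we obtain $[Q]_1\le e^{C_1\kappa}[\Xi]_{50}$. For $C_0\ge1$, the part of $\Xi$ with $o(a)>C_0L$ comes from $e^fQ$. It contributes at most $2^{-C_0L}e^{C_1\kappa}100^{2L}[Q]_1$ to $[\Xi]_{50}$, and can be absorbed in the left side if $C_0$ is large. Thus the remaining part $\Xi'$ satisfies $[Q]_1\le e^{CL}[\Xi']_1$. Finally, $[P]_1\le[\Xi']_1+e^{C_1\kappa}[Q]_1$.
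\end{proof}

\subsection{Good configurations}
For an integer $J\ge1$, put
\[m_i=e^{i^4},\qquad J_i=(i!)^4J,\qquad R_i=e^{i^4/2+i^2}J.\]

\begin{defn}
Let $(v_j)$ be a family in $\Lambda$, indexed by a finite interval containing $0$, with $v_0=1$. Put $B_i=\{j:m_i<|j|\le m_{i+1},\ |\pi(v_j)|\le J_{i+2}\}$. The family is \emph{$i_0$-good} if, for all $i\ge i_0$:
\begin{enumerate}
\item[(G1)] $|v_j|\le R_i$ whenever $|j|\le m_i$;
\item[(G2)] either $B_i$ is empty, or there is $v_*\in\{v_j:j\in B_i\}$ such that $|\gamma_0(v_*)|\ge e^{2i^2}R_i$ and $|v_jv_*^{-1}|\le R_i$ for all $j\in B_i$.
\end{enumerate}
\end{defn}

Thus at each scale the planar projection comes back near the origin in at most one cluster, and this cluster is far away in a third direction.

\begin{prop}\label{nonzero}
The following holds for all large $i_0$, independently of $J$. Let $(v_j)$ be $i_0$-good, and let $G_j\in\cB_J$. Suppose that $\nu(G_0)=b\in\Z^2$, that $\nu(v_jG_j)\ge b$ for all $j$, and that the inequality is strict for $0<|j|\le m_{i_0}$. Then $\sum_jv_jG_j\ne0$.
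\end{prop}
\begin{proof}
Discard the zero terms, and put $S_i=\sum_{|j|\le m_i}v_jG_j$. By Lemma \ref{size}, $|b|\le CJ$ and $\deg\pi(v_j)\ge-CJ$. Also, $v_jG_j$ is supported in $\pi(v_j)+\{a_1,a_2\ge-CJ\}$. Consequently, for $L\ge J$,
\begin{equation}\label{local}
\text{only terms with }|\pi(v_j)|\le CL\text{ affect the coefficients at }|a|\le L.
\end{equation}

\emph{Case A.} We show that $\nu(S_i)=b$ for all $i\ge i_0$. This is clear for $i_0$. Suppose that it holds for $i$ and fails for $i+1$. By \eqref{local}, $B_i$ is non-empty and $\lc(S_i)=-\lc(v_*)\lc(S'')$, where $S''=\sum_{j\in B_i}v_jv_*^{-1}G_j$. Both $S_i$ and $S''$ belong to $\cB_{CR_i}$. Lemma \ref{size}(2) gives $|\gamma_0(v_*)|\le CR_i$, which contradicts (G2).

\emph{Case B.} We show by induction that for all $i\ge i_0$,
\begin{equation}\label{ind}
S_i\text{ has a coefficient of modulus at least }\exp(-i^4J_i)\text{ at some }|a|\le J_i.
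\end{equation}
For $i_0$, take $a=b$ and use Lemma \ref{size}(2). If $B_i$ is empty, the inductive step follows from \eqref{local}. Otherwise put
\[L=i^3J_i,\qquad f=f_{v_*},\qquad r^d=\kappa_0L/|\gamma(v_*)|,\qquad r_1^d=L/R_i.\]
Since $e^{2i^2}R_i\le|\gamma(v_*)|\le C|v_*|\le CR_{i+1}$, for large $i$ we have
\[e^{-i^4}\le r\le e^{-i^2/d}r_1,\qquad r_1\le e^{-i^4/3d},\qquad|v_*|\le e^{Ci^3}|\gamma(v_*)|.\]
In particular $C|v_*|r^{1/2}\le|\gamma(v_*)|/2$, so Lemma \ref{pade} applies to $f$ and $r$.

By \eqref{local}, the coefficients of $S_{i+1}$ with $o(a)\le C_0L$ only involve terms with $|\pi(v_j)|\le CL\le J_{i+2}$. Let $S'$ be the sum of these terms with $|j|\le m_i$. Let $e^fS''$ be the sum of the others, whose indices lie in $B_i$. Each term of $S'$ or $S''$ has the form $\lc(v_j)z^{\pi(v_j)}G_je^{f_v}$ with $|v|\le R_i$, and is supported in degrees at least $-CJ$. By Lemma \ref{size}(1), its norm at radius $r_1$ is at most $e^{CL}r_1^{-CJ}\le e^{CL}$. There are at most $e^L$ terms. Thus $\|S'\|_{r_1}+\|S''\|_{r_1}\le e^{CL}$.

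Let $P$ and $Q$ be the parts of $S'$ and $S''$ with $o(a)\le L$. Then
\[\|S'+e^fS''-(P+e^fQ)\|_r\le e^{CL}(r/r_1)^L\le\exp(-i^5J_i/2d).\]
On the other hand, \eqref{ind} gives $\|P\|_r\ge\exp(-i^4J_i)\,r^{2J_i}\ge\exp(-3i^4J_i)$. By Lemma \ref{pade},
\[\sum_{o(a)\le C_0L}|(S_{i+1})_a|\,r^{o(a)}\ge\exp(-4i^4J_i).\]
The non-zero terms of this sum have $|a|\le CL\le J_{i+1}$. There are at most $e^L$ of them, and their weights are at most $r^{-CJ}\le e^L$. So some coefficient has modulus at least $\exp(-5i^4J_i)$, which proves \eqref{ind} for $i+1$.

In both cases, $S_i$ is the whole sum when $i$ is large.
\end{proof}

\subsection{The probability of a good configuration}
We return to the $n$ blocks of Section \ref{s6}, with $v_j=X_{jN}$. Fix $M,T\ge1$, and put $J=\lceil M\sqrt N\rceil$.

\begin{lem}\label{good}
Suppose that $\delta_k^2nN\le T$, that $N$ is large in terms of $T$, and that $i_0$ is large in terms of $M$ and $T$. For each $0\le l<n$, the family $(v_{l+j}v_l^{-1})_{-l\le j<n-l}$ is $i_0$-good with probability at least $1-C_T/i_0$, where $C_T$ does not depend on $M$ or $N$.
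\end{lem}
\begin{proof}
The parts with $j>0$ and $j<0$ are independent, and satisfy the same estimates. We may thus write the estimates for $l=0$. In this proof constants may depend on $T$. Fix $i\ge i_0$, and put $W=J_{i+2}$ and $Z_j=\pi(v_j)$.

For $j\le n$ we have $\E\max_{j'\le j}|v_{j'}|^2\le CjN$. So (G1) fails with probability at most $Ce^{-2i^2}$. We also use the local limit theorem on the lattice $\pi(\Lambda)$ \cite[Section 7]{Sp}. Its Fourier proof is uniform in $k$, by \eqref{lazy} and because the characteristic functions have equicontinuous second derivatives. Together with Lemma \ref{anti}(2), it gives
\[\sup_y\P(|Z_j-y|\le2W)\le\frac{CW^2}{jN}\quad(j\ge1),\qquad\P(|Z_j|\le W)\ge\frac{cW^2}{jN}\quad(W^2/N\le j\le n).\]

Let $m_i\le j_1\le j_2\le n$. The expected number of $j\in[j_1,2j_2]$ with $|Z_j-y|\le2W$ is at most $C(W^2/N)(1+\log(j_2/j_1))$. After a visit within distance $W$ of $y$, the expected number of such $j$ among the next $m_i$ indices is at least $c(W^2/N)\log(m_iN/W^2)\ge c(W^2/N)i^4$. Therefore
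\begin{equation}\label{hit}
\P\big(|Z_j-y|\le W\text{ for some }j\in[j_1,j_2]\big)\le C\,\frac{1+\log(j_2/j_1)}{i^4}.
\end{equation}

Condition (G2) holds, with $v_*$ the position at the index of $B_i$ closest to $0$, unless one of the following events or its mirror image occurs.
\begin{enumerate}
\item $B_i$ contains indices of both signs, or two positive indices more than $m_i$ apart. Since $\log(m_{i+1}/m_i)\le Ci^3$, independence, the strong Markov property and \eqref{hit} bound the probability by $C/i^2$.
\item The walk moves farther than $R_i$ during the $m_i$ indices after the first positive element of $B_i$. This has probability at most $Ce^{-2i^2}$.
\item $B_i$ meets $[m_i,e^{8i^2}m_i]$. By \eqref{hit}, this has probability at most $C/i^2$.
\item Some $j\ge e^{8i^2}m_i$ has $|Z_j|\le W$ and $|\gamma_0(v_j)|\le e^{2i^2}R_i$. By Lemma \ref{anti}(2) applied to $(\pi,\gamma_0)$, this has probability at most
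\[\sum_{j\ge e^{8i^2}m_i}CW^2e^{2i^2}R_i(jN)^{-3/2}\le CM^3((i+2)!)^8e^{-i^2}\le1/i^2.\]
\end{enumerate}
Summing over $i\ge i_0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{layer} in the remaining case]
Omit the $j$-th block if $|X_iv_j^{-1}|>J$ at some time $i$ of that block. When $\delta_k^2N\le1$, this has probability at most $C/M^2$. For the other blocks, the coordinates of $v_j^{-1}\mathcal S_j$ lie in $\cB_J$.

Suppose that the configuration seen from a remaining block $j$ is $i_0$-good, and that $b\notin\mathcal P_l$ for $0<|l-j|\le m_{i_0}$. Then $(j,b)$ is protected. Indeed, given a relation as in the definition, choose a coordinate in which $\Psi_j$ has valuation $b$, divide by $v_j$, and apply Proposition \ref{nonzero}. Now Lemmas \ref{prot} and \ref{good}, together with \eqref{coll} for $p=2$, show that whenever $\delta_k^2nN\le T$,
\[\frac{\bar H_{nN}(\mu_k)}{nN}\ge\frac{\bar H_{N'}(\mu_k)}N-\frac C{M^2}-\frac{C_T}{i_0}-\frac{Cm_{i_0}\E_{\mu_k}\varrho_N}{\eta N}.\]

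If $\delta_k=0$, let $n\to\infty$. Otherwise take $n=\lfloor T/(\delta_k^2N)\rfloor$. For large $k$, Lemma \ref{drift} then bounds the left side by $\bar h(\mu_k)+C/\sqrt T$. Letting $k\to\infty$, we get
\[\liminf_k\bar h(\mu_k)\ge\frac{N'}N\,\bar h(\mu)-\frac C{\sqrt T}-\frac C{M^2}-\frac{C_T}{i_0}-\frac{Cm_{i_0}\E_\mu\varrho_N}{\eta N}.\]
The last term tends to zero as $N\to\infty$, by Lemma \ref{zero}. We then let $i_0\to\infty$, and finally $M,T\to\infty$ and $\eta\to0$.
\end{proof}

\section{The proofs of the main results}\label{s8}
\begin{proof}[Proof of Theorem \ref{ext}]
We may assume that the fields are algebraically closed. Choose a normal subgroup $G_1$ of finite index whose image in each of the given representations has connected closure. Replacing $N$ by $N\cap G_1$ changes the quotient by a finite kernel, which does not affect entropy. Passing to $G_1$ then multiplies all entropies by the index. So we may assume that $G=G_1$, and that \eqref{lazy} holds.

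Intersect each factor of the filtration with a composition series of its representation. We obtain a filtration whose factors embed in irreducible representations. For each factor, Lemma \ref{sup} and Proposition \ref{layer} show that the entropy it adds is a supremum of functions that are lower semicontinuous along our sequence. Summing over the factors gives the inequality. The last assertion follows from \eqref{usc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\K$ is algebraically closed and that $G$ has connected Zariski closure. Make $G$ block upper triangular, with irreducible diagonal blocks $\tau_i$ acting on spaces $V_i$. Put $N=\bigcap_i\ker\tau_i$. Filtering $N$ by the distance from the diagonal gives factors that embed equivariantly in $\bigoplus_i\operatorname{Hom}(V_{i+p},V_i)$, for $p\ge1$. So $N$ is linearly filtered.

In $G/N$ we have
\[H(\bar w_n\mid\bar w_{2n})\le\sum_iH(\tau_i(w_n)\mid\tau_i(w_{2n}))\le Cn^{1-c}.\]
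Here we used Proposition \ref{irred} when $\dim V_i\ge2$, and $H(\tau_i(w_n))\le C\log(2n)$ otherwise. By the analogue of \eqref{tele}, $H(\bar\mu_k^{*n})/n$ converges to $h(\bar\mu_k)$ uniformly for large $k$. Hence $h(\bar\mu_k)\to h(\bar\mu)$, and Theorem \ref{ext} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{meta}]
We may assume that $G$ is metabelian. Then $N=[G,G]$ is a finitely generated module over the Noetherian ring $R=\Z[G/N]$. It has a finite filtration with factors $R/\mathfrak p$, where $\mathfrak p$ is prime. Each factor embeds in its fraction field, on which $G$ acts by a character. So $N$ is linearly filtered. Since $h=0$ on the abelian group $G/N$, Theorem \ref{ext} applies.
\end{proof}

\end{document}
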